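\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\II}{\mathrm{I}}
\newcommand{\Ob}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\dimA}{\dim_{\mathrm A}}
\newcommand{\dimP}{\dim_{\mathrm P}}
\newcommand{\dimB}{\overline{\dim}_{\mathrm B}}
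\newcommand{\spt}{\operatorname{spt}}
\newcommand{\cell}[1]{\langle #1\rangle}

\title{Projections of Ahlfors-regular sets in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{28A80, 28A78, 37C45}
\keywords{Orthogonal projections, Shannon entropy, Ahlfors-regular sets, Assouad dimension, Schubert varieties}

\begin{document}

\begin{abstract}
We use the submodularity of Shannon entropy to show that the exceptional projections of an Ahlfors-regular set in $\R^d$ lie on countably many Schubert varieties. This extends planar theorems of Orponen and Wu, in sharp form, to every dimension and codimension. We also obtain a formula for the Hausdorff dimension of every projection of an ergodic $\times b$-invariant measure on $\T^d$.
\end{abstract}
\maketitle

\section{Introduction}
Projection theorems say that a set seldom loses more dimension under a linear map than it must. Fix integers $1\le k<d$ and let $\G$ be the Grassmannian of subspaces of $\R^d$ of codimension $k$. For any subspace $V$, let $\pi_V$ be the orthogonal projection with kernel $V$. Marstrand \cite{Mar} and Mattila \cite{Mat} proved that a Borel set $K$ with $\dimH K=s$ satisfies
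\[
\dimH\pi_VK=\min\{s,k\}
\]
for almost every $V\in\G$. The exceptional $V$ form a set of dimension at most $k(d-k)-|s-k|$; see \cite{Mat,Fal}.

Much more is true for regular sets in the plane. Orponen \cite{Or24} showed that an Ahlfors $s$-regular set has projections of upper box dimension $\min\{s,1\}$ outside a zero-dimensional set of directions, and proved a $\delta$-discretised form of this statement. He had earlier treated the Assouad dimension of arbitrary planar sets \cite{Or21}. Wu \cite{Wu} proved that both exceptional sets are countable.

To our knowledge the corresponding problem in $\R^d$ has remained open. For Assouad dimension there is an almost-everywhere theorem \cite{Fr}; see also \cite{FFS}. The discretised theorem of He \cite{He} allows very small sets of subspaces, but gives the exponent $ks/d+\epsilon$. Stronger results are known for self-similar and self-affine measures under separation or irreducibility hypotheses \cite{Ho15,AS,BKK,LPZ}. See also the recent preprint \cite{OS} on sticky Furstenberg sets.

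We solve this problem for all $d$ and $k$. The exceptional set need no longer be countable, as one sees by projecting a segment in $\R^3$ to lines. Its correct description is in terms of the obstructions defined below. Our notion of regularity is that of \cite{Or24,OR}.

\begin{definition}
A set $K\subset\R^d$ is \emph{upper $(s,C)$-regular} if, whenever $0<r\le R$, its intersection with any ball of radius $R$ can be covered by $C(R/r)^s$ balls of radius $r$. The \emph{Assouad dimension} $\dimA K$ is the infimum of the $s$ for which this holds with some $C$.

A Borel probability measure $\mu$ is \emph{$(s,C)$-regular} if $\spt\mu$ is upper $(s,C)$-regular and $\mu(B(x,r))\le Cr^s$ for every ball. In that case we also call the set $\spt\mu$ $(s,C)$-regular.
\end{definition}

\begin{definition}
An \emph{$s$-obstruction} is a Schubert variety
\[
\Ob(W,j)=\{V\in\G:\dim(V\cap W)\ge j\},
\]
where $W$ is a subspace of $\R^d$ and $j$ is an integer with
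\[
j>\max\{s,\dim W\}-\min\{s,k\}.
\]
\end{definition}

A non-empty $\Ob(W,j)$ has codimension $j(k-\dim W+j)$. Both factors are positive integers, the first exceeds $s-k$, and the second exceeds $k-s$. So an $s$-obstruction has codimension strictly greater than $|s-k|$. When $d=2$ and $0<s<2$, the non-empty obstructions are the single directions.

We write $\HH_\delta$ for Shannon entropy with respect to a grid of mesh $\delta$.

\begin{theorem}\label{thm.entropy}
Let $0<s\le d$ and $C,\epsilon,\eta>0$. There is $\delta_0=\delta_0(d,s,C,\epsilon,\eta)>0$ with the following property. Let $X$ be distributed by an $(s,C)$-regular measure on $[0,1]^d$. Let $\sigma$ be a probability measure on $\G$ giving mass at most $C\rho^\epsilon$ to the $\rho$-neighbourhood of every $s$-obstruction, for all $\rho>0$. Then
\[
\int\HH_\delta(\pi_VX)\,d\sigma(V)\ge(\min\{s,k\}-\eta)\log(1/\delta)
\qquad(0<\delta<\delta_0).
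\]
\end{theorem}

For a fixed set we can describe the exceptional subspaces.

\begin{theorem}\label{thm.sets}
Let $K\subset\R^d$ be non-empty and bounded, and let $s=\dimA K$. For all $V\in\G$ outside countably many $s$-obstructions, the following hold.
\begin{enumerate}
\item $\dimA\pi_VK\ge\min\{s,k\}$.
\item If $K$ is $(s,C)$-regular, then $\dimP\pi_VK=\min\{s,k\}$.
\item If $s\le k$, then $\dimB\pi_VK=\dimB K$.
\end{enumerate}
In particular, the exceptional set has packing dimension at most
\begin{equation}\label{eq.bound}
k(d-k)-1-\lfloor|s-k|\rfloor.
\end{equation}
\end{theorem}

Every obstruction occurs, and \eqref{eq.bound} is attained for all $0<s<d$; see section \ref{section.sharp}.

In an arithmetic setting we can identify the subspaces $W$. Let $b\ge2$ be an integer and identify $\T^d$ with $[0,1)^d$. Given a measure $\mm$ on $\T^d$ invariant under $x\mapsto bx$, and a rational subspace $W$, let $\mm_W$ be the image of $\mm$ on the quotient torus $\R^d/(\Z^d+W)$. Write $h_{\rm KS}$ for Kolmogorov--Sinai entropy, and $\dimH\nu=\inf\{\dimH A:\nu(A)>0\}$.

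\begin{theorem}\label{thm.torus}
Let $\mm$ be an ergodic $\times b$-invariant probability measure on $\T^d$. For every $V\in\G$,
\[
\dimH\pi_V\mm=\min_{W\ \mathrm{rational}}\Big\{\frac{h_{\rm KS}(\mm_W)}{\log b}+\dim W-\dim(V\cap W)\Big\}.
\]
Suppose that $\dim(V\cap W)=\max\{0,\dim W-k\}$ for every rational $W$. Then $\dimH\pi_VK=\min\{k,\dimH K\}$ for every non-empty closed $\times b$-invariant $K\subset\T^d$.
\end{theorem}

For instance, if $A_1,\dots,A_d\subset\T$ are non-empty, closed and $\times b$-invariant, and $t_1,\dots,t_d$ are linearly independent over $\mathbb Q$, then
\[
\dimH(t_1A_1+\dots+t_dA_d)=\min\Big\{1,\sum_i\dimH A_i\Big\}.
\]
No Diophantine condition is needed. Theorem \ref{thm.torus} is the higher-dimensional form of Furstenberg's conjecture on projections of the one-dimensional Sierpi\'nski gasket, which Hochman proved in \cite{Ho14}. Ergodic measures on the line are treated in \cite{JR} under exponential separation. Bernoulli measures with $k=1$ are covered by Rapaport \cite{Ra} when there are no exact overlaps, and by the recent preprint \cite{OAI} in general.

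\subsection{Proof sketch}
O'Regan \cite{OR} obtained a sum-product theorem by recasting Orponen's result as an entropy estimate and feeding it into the submodular inequality, following \cite{MO}. We apply the same combination on the lattice of subspaces.

After zooming in, we may replace our measure by a stationary ergodic random measure. Let $h(V)$ be the entropy dimension of its image under $\pi_V$. For every subspace $W$ there is a trivial bound
\begin{equation}\label{eq.trivial}
h(V)\le h(W)+\dim W-\dim(V\cap W).
\end{equation}
Submodularity of $h$ shows that equality holds for some \emph{rigid} $W$. Loosely, this means that the fibres of $\pi_W$ span $W$, while the projected measure does not look like Lebesgue measure in any direction.

Now tilt a rigid $W$ slightly. The pieces of the measure lying along one fibre slide relative to each other. Unless the entropy grows, the projected measure must be nearly invariant under these slides, which rigidity forbids. So a rigid subspace is a strict local minimum of $h$, and there are only countably many of them.

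\begin{remark}
Several ideas are borrowed. The comparison of nearby projections, and countability through strict local minima, are due to Wu \cite{Wu} in the plane; a related mechanism drives \cite{Or24}. Proposition \ref{prop.growth} is a variant of Hochman's inverse theorems \cite{Ho14,Ho15}, although we prove it directly. Random measures and local entropy averages come from \cite{Fu08,HS}, and averaging over grids is as in \cite{Va}. Section \ref{section.torus} follows the strategy of approximation by exact overlaps used in \cite{Ho14,Ra}. The step which makes all dimensions accessible is the reduction to rigid subspaces. Our argument gives no effective value of $\delta_0$.
\end{remark}

\section{Preliminaries}
\subsection{Entropy}
Fix an integer $b\ge2$; outside section \ref{section.torus} one may take $b=2$. Logarithms are to base $b$. We write $\HH$ for Shannon entropy and $\II$ for mutual information. For $y\in\R^p$ and $n\in\Z$ put $\cell y_n=\lfloor b^ny\rfloor\in\Z^p$. For a bounded random variable $Y$ in $\R^p$, and $n\le n'$, define
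\[
\HH^n(Y)=\int_{[0,1)^p}\HH(\cell{Y+b^{-n}z}_n)\,dz,
\qquad
\HH^{n,n'}(Y)=\HH^{n'}(Y)-\HH^n(Y).
\]
We use the same notation for the law of $Y$. Conditional versions are defined by averaging over conditional laws. These quantities are translation invariant, and
\[
\HH^{n+1}(Y/b)=\HH^n(Y)=\HH(\cell Y_n)+O_p(1).
\]
Let $\zeta$ be independent of $Y$ and uniform on $[0,b^{-n_0})^p$, where $n_0\le n$. Put $[Y]_i=\cell{Y+\zeta}_i$. Then
\begin{equation}\label{eq.grid}
\HH^{n,n'}(Y)=\HH\big([Y]_{n'}\,\big|\,[Y]_n,\zeta\big).
\end{equation}
Hence $\HH^{n,n'}$, like $\HH^n$, is a concave function of the law, and $0\le\HH^{n,n'}\le p(n'-n)$.

For probability measures on $\R^p$ let
\[
\varrho(\nu,\nu')=\inf\Ex\min\{1,|Y-Y'|\},
\]
the infimum being over couplings of $\nu$ and $\nu'$. This metric is convex and translation invariant, and it metrises weak convergence.

\begin{lemma}[Continuity]\label{lem.cont}
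For fixed $n\le n'$, the function $\HH^{n,n'}$ is uniformly continuous with respect to $\varrho$.
\end{lemma}
\begin{proof}
Suppose $\Ex\min\{1,|Y-Y'|\}\le\epsilon$. As $\zeta$ is uniform, the event $E=\{[Y]_{n'}\ne[Y']_{n'}\}$ has probability $O_{p,n'}(\epsilon)$. Conditioning also on $1_E$ changes \eqref{eq.grid} by at most $\HH(1_E)$, for $Y$ and for $Y'$. After this, the two contributions from $E^c$ agree, and those from $E$ are at most $p(n'-n)\pr(E)$.
\end{proof}

We use the following form of submodularity; see \cite{MO} or \cite[Section 2]{OR}.

\begin{lemma}[Submodularity]\label{lem.submod}
Let $Y_1,\dots,Y_4$ be finitely valued random variables. Suppose that each of $Y_1,Y_2$ determines $Y_3$ up to $N$ choices, and that $(Y_1,Y_2)$ determines $Y_4$ up to $N$ choices. Then
\[
\HH(Y_3)+\HH(Y_4)\le\HH(Y_1)+\HH(Y_2)+O_N(1).
\]
\end{lemma}

\subsection{CP-distributions}
Let $\Omega$ be the space of sequences of digits from $\{0,\dots,b-1\}^d$. We regard a finite or infinite sequence $(x_i)$ as the point $\sum x_ib^{-i}$. By choosing expansions, we regard measures on $[0,1]^d$ as elements of the compact space $\mathcal P(\Omega)$ of probability measures on $\Omega$. If the word $u$ has $\mu[u]>0$, let $\mu^u$ be the conditional law of the digits following $u$. The operator
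\[
T\psi(\mu)=\sum_{|u|=1}\mu[u]\,\psi(\mu^u)
\]
preserves continuous functions on $\mathcal P(\Omega)$.

A \emph{CP-distribution} is a probability measure $P$ on $\mathcal P(\Omega)$ with $\int T\psi\,dP=\int\psi\,dP$ for all continuous $\psi$. It is \emph{ergodic} if the $T$-invariant functions in $L^2(P)$ are constant. Every CP-distribution is an average of ergodic ones, by the ergodic decomposition for stationary Markov chains.

Given $P$, pick $\mu$ with law $P$ and then $X$ with law $\mu$. Let $X_L$ be the word formed by the first $L$ digits of $X$. Given $(\mu,X_L)$, the point $b^L(X-X_L)$ has law $\mu^{X_L}$, and $\mu^{X_L}$ has law $P$. \emph{All entropies and mutual informations of these random variables are conditional on $\mu$.}

For a linear map $\pi:\R^d\to\R^p$ and $n\ge0$, put
\[
\psi_{n,\pi}(\mu)=\HH^{n,n+1}(\pi\mu),
\qquad
e_n(\pi)=\int\psi_{n,\pi}\,dP=\HH^{n,n+1}(\pi X).
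\]
By Lemma \ref{lem.cont}, $\psi_{n,\pi}(\mu)$ is jointly continuous in $(\pi,\mu)$. Scaling and stationarity give
\begin{equation}\label{eq.shift}
\HH^{n}(\pi X\mid X_L)=\HH^{n-L}(\pi X),
\qquad
\HH^{n,n+1}(\pi X\mid X_L)=e_{n-L}(\pi)
\end{equation}
for $n\ge L$. By concavity, $e_n(\pi)$ is therefore non-decreasing in $n$. Set
\[
h(\pi)=\sup_ne_n(\pi)=\lim_{n\to\infty}\HH^n(\pi X)/n.
\]
The limit depends only on $\ker\pi$, and we write $h(V)=h(\pi_V)$. We write $h_P$ when $P$ needs to be specified.

\begin{lemma}\label{lem.h}
The function $h$ is lower semicontinuous on each Grassmannian and has the following properties.
\begin{enumerate}
\item If $V\subset S$, then $h(S)\le h(V)\le h(S)+\dim S-\dim V$.
\item $h(V\cap W)+h(V+W)\le h(V)+h(W)$.
\item $\II(X_L;\pi X)\le Lh(\pi)$.
\item If $A$ is linear and $F=\ker\pi\cap\ker A$, then as $r\to\infty$,
\[
\HH(\cell{AX}_r\mid\pi X)\ge r\big(h(F)-h(\pi)\big)-o(r).
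\]
\end{enumerate}
\end{lemma}
\begin{proof}
A supremum of continuous functions is lower semicontinuous. For (1), note that $\pi_VX$ consists of $\pi_SX$ and $\dim S-\dim V$ further bounded coordinates. For (2), the map $\pi_{V+W}$ factors linearly through each of $\pi_V,\pi_W$, and $\pi_{V\cap W}$ factors linearly through $(\pi_V,\pi_W)$. Apply Lemma \ref{lem.submod} at scale $b^{-n}$ and divide by $n$.

By \eqref{eq.shift}, for $n\ge L$,
\[
\II(X_L;[\pi X]_n\mid\zeta)=\HH^n(\pi X)-\HH^{n-L}(\pi X)\le Lh(\pi).
\]
Letting $n\to\infty$ gives (3). For (4), let $J=(\cell{\pi X_r}_r,\cell{AX_r}_r)$. Then $\HH(J)=rh(F)+o(r)$, while $\II(J;\pi X)\le rh(\pi)$ by (3). Finally $\HH(J\mid\pi X)\le\HH(\cell{AX}_r\mid\pi X)+O(1)$.
\end{proof}

Applying (1) to $V\subset V+W$ and $W\subset V+W$ proves \eqref{eq.trivial}.

Concavity gives $\HH^{i+l,i+l+1}(\pi\mu)\ge T^i\psi_{l,\pi}(\mu)$ for every $\mu\in\mathcal P(\Omega)$. Summing over $i$,
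\begin{equation}\label{eq.lea}
\HH^m(\pi\mu)\ge\sum_{i=0}^{m-1}T^i\psi_{l,\pi}(\mu)-pl.
\end{equation}

\begin{lemma}[Uniformity]\label{lem.ergodic}
Let $P$ be ergodic, let $\Pi$ be a compact set of linear maps $\R^d\to\R^p$, and let $l\in\N$, $\epsilon>0$. Then, as $m\to\infty$,
\[
P\big\{\mu:\HH^m(\pi\mu)\ge m(e_l(\pi)-\epsilon)\text{ for all }\pi\in\Pi\big\}\to1.
\]
\end{lemma}
\begin{proof}
The functions $\psi_{l,\pi}$, $\pi\in\Pi$, have a finite $\epsilon/4$-net in the uniform norm. Apply the mean ergodic theorem for $T$ to each member of the net, and use \eqref{eq.lea}.
\end{proof}

\section{Proof of Theorems \ref{thm.entropy} and \ref{thm.sets}}
In the first three subsections $P$ is a fixed ergodic CP-distribution.

\subsection{Rigid subspaces}
Put $g(V)=h(V)+\dim V$. By Lemma \ref{lem.h}, $h$ is non-increasing and $g$ is non-decreasing with respect to inclusion, and both are submodular.

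\begin{definition}
A subspace $W$ is \emph{rigid} if $h(F)>h(W)$ for every $F\subsetneq W$, and $g(S)>g(W)$ for every $S\supsetneq W$.
\end{definition}

\begin{lemma}\label{lem.reduction}
For every subspace $V$ there is a rigid $W$ for which equality holds in \eqref{eq.trivial}.
\end{lemma}
\begin{proof}
Choose $S\supset V$ maximal with $g(S)=g(V)$. Then choose $W\subset S$ minimal with $h(W)=h(S)$. The first condition of rigidity holds by minimality.

For the second, let $S'\supset W$ satisfy $g(S')=g(W)$. Since $W\subset S\cap S'$, submodularity gives
\[
g(S+S')\le g(S)+g(S')-g(S\cap S')\le g(S).
\]
By maximality $S'\subset S$. Hence $h(S')=h(W)$, and so $\dim S'=\dim W$. Thus $W$ is rigid.

Since $V+W$ lies between $V$ and $S$, we have $g(V+W)=g(S)$. Since it lies between $W$ and $S$, we have $h(V+W)=h(S)$. Therefore $V+W=S$, and
\[
h(V)=h(S)+\dim S-\dim V=h(W)+\dim W-\dim(V\cap W).\qedhere
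\]
\end{proof}

\subsection{Entropy growth}
The next proposition concerns what happens when each cylinder of a projected measure is translated separately. If the entropy does not grow, the translations must be almost constant on fibres.

\begin{proposition}\label{prop.growth}
Let $p\ge1$, let $\pi:\R^d\to\R^p$ be a linear surjection with rigid kernel, and write $\alpha=h(\pi)$. For every $r\ge1$ there are $M,l\in\N$, with $l\ge M$, and $\kappa>0$ with the following property. Let $L\ge0$ and $n\ge L+l$, and let $\Delta\in\R^p$ be a function of $X_L$. If
\begin{equation}\label{eq.nogrowth}
\HH^{n-M,n+M}(\pi X+\Delta)\le2M\alpha+\kappa,
\end{equation}
then
\[
\HH\big(\cell\Delta_{n+r}\,\big|\,\cell\Delta_n,\pi X\big)\le2p+2.
\]
\end{proposition}

\begin{proof}
We will choose an integer $m$ large in terms of $r$, and then $M\ge m$ large in terms of $m$. Put $\kappa=1/M$, and take $l\ge M$ with $2M(\alpha-e_{l-M}(\pi))\le\kappa$. In this proof $o(1)$ denotes a quantity tending to $0$ as $M\to\infty$ with $m$ fixed, uniformly in $L,n,\Delta$.

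\emph{Step 1: two small mutual informations.} Write
\[
G=\cell\Delta_n,\qquad\theta=b^n\Delta-G\in[0,1)^p,\qquad Y=\pi X,\qquad Y'=Y+b^{-n}\theta.
\]
Use one random shift $\zeta$ for both $Y$ and $Y'$, uniform on $[0,1)^p$ and independent of $(\mu,X)$. In this step everything is conditioned on $\zeta$ as well as $\mu$. Put
\[
B=[Y]_{n-M},\quad B'=[Y']_{n-M},\quad D=[Y]_{n+M},\quad D'=[Y']_{n+M}.
\]
Given $G$, the variable $Y'$ is a translate of $\pi X+\Delta$. So concavity and \eqref{eq.nogrowth} give $\HH(D'\mid B',G)\le2M\alpha+\kappa$. Given $X_L$, it is a translate of $\pi X$. So \eqref{eq.shift} gives
\[
\HH(D'\mid B',X_L)\ge2Me_{l-M}(\pi)\ge2M\alpha-\kappa.
\]
As $G$ is a function of $X_L$, we obtain $\II(X_L;D'\mid B',G)\le2\kappa$. The same argument applies to $Y$, because $e_i(\pi)\le\alpha$ for all $i$. Thus
\begin{equation}\label{eq.info1}
\II(X_L;D\mid B,G)\le2\kappa=o(1).
\end{equation}
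We have $\pr(B\ne B')\le pb^{-M}$, and each of $B,B'$ determines the other up to $2^p$ choices. Hence $\HH(B\mid B')+\HH(B'\mid B)=o(1)$. Since $D'$ determines $B'$, the chain rule gives
\begin{equation}\label{eq.info2}
\begin{split}
\II(X_L;D'\mid B,G)&\le\HH(B'\mid B)+\II(X_L;D',B\mid B',G)\\
&\le\HH(B'\mid B)+2\kappa+\HH(B\mid B')=o(1).
\end{split}
\end{equation}

\emph{Step 2: approximate translation invariance.} Let $\F$ be the $\sigma$-algebra generated by $\mu,\zeta,G,B$. Let $\lambda,\lambda'$ be the conditional laws of $b^nY,b^nY'$ given $\F$. Let $\lambda_*,\lambda'_*$ be their conditional laws given $\F$ and $X_L$.

The variables $D,D'$ locate $b^nY,b^nY'$ to within $\sqrt p\,b^{-M}$. So \eqref{eq.info1}, \eqref{eq.info2} and Pinsker's inequality give
\[
\Ex\varrho(\lambda_*,\lambda)=o(1),\qquad\Ex\varrho(\lambda'_*,\lambda')=o(1).
\]
Now $\lambda'_*$ is the translate $\lambda_*+\theta$. It follows that $\Ex\varrho(\lambda+\theta,\lambda')=o(1)$.

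Draw $\theta_1,\theta_2$ from the conditional law of $\theta$ given $\F$, so that $\theta_1,\theta_2,X$ are conditionally independent given $\F$. Put $v=\theta_1-\theta_2$. The triangle inequality gives $\Ex\varrho(\lambda+v,\lambda)=o(1)$.

Let $\tau_v$ be the law of $iv$, with $i$ uniform in $\{0,\dots,b^m-1\}$. Then $\varrho(\lambda*\tau_v,\lambda)\le b^m\varrho(\lambda+v,\lambda)$. Write $\Phi=\HH^{-m,0}$. By Lemma \ref{lem.cont} and concavity,
\begin{equation}\label{eq.upper}
\Ex\Phi(\lambda*\tau_v)\le\Ex\Phi(\lambda)+o(1)\le\HH^{n-m,n}(\pi X)+o(1)\le m\alpha+o(1).
\end{equation}

\emph{Step 3: the vector $v$ is usually short.} Let $R=X_{n-m}$; this determines $G$, since $n-m\ge L$. Let $\nu_R$ be the law of $b^nY$ given $\mu$ and $R$. It is a translate of $\pi\mu^R$ dilated by $b^m$. It is also the law of $b^nY$ given $\F$ and $R$, unless the image under $\pi$ of the cube corresponding to $R$ meets a wall of the grid defining $B$. That event has probability $O(b^{m-M})$. By concavity and \eqref{eq.upper},
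\begin{equation}\label{eq.pieces}
\Ex\Phi(\nu_R*\tau_v)\le\Ex\Phi(\lambda*\tau_v)+o(1)\le m\alpha+o(1).
\end{equation}

The support of $\nu_R*\tau_v$ has diameter $O(b^m)$. So $\Phi(\nu_R*\tau_v)=\HH^0(\nu_R*\tau_v)-O(1)$, and concavity gives, for every $v$,
\begin{equation}\label{eq.lower1}
\Phi(\nu_R*\tau_v)\ge\HH^m(\pi\mu^R)-O(1).
\end{equation}
Suppose that $|v|\ge b^{-r}$, and let $\pi_v$ be the orthogonal projection of $\R^p$ with kernel $\R v$. Take independent $\xi,\xi'$ with laws $\nu_R,\tau_v$. Since $\cell{\xi+\xi'}_0$ determines $\cell{\pi_v\xi}_0$ up to $O(1)$ choices,
\[
\HH(\cell{\xi+\xi'}_0)\ge\HH(\cell{\pi_v\xi}_0)+\HH(\cell{\xi+\xi'}_0\mid\xi)-O(1).
\]
A unit cube contains $O(b^r)$ points of a progression with step $v$. Therefore, in this case,
\begin{equation}\label{eq.lower2}
\Phi(\nu_R*\tau_v)\ge\HH^m(\pi_v\pi\mu^R)+m-r-O(1).
\end{equation}

For each unit vector $u$, the kernel of $\pi_u\pi$ contains $\ker\pi$ with codimension one. Rigidity gives $h(\pi_u\pi)>\alpha-1$. The open sets $\{u:e_i(\pi_u\pi)>\alpha-1+2/i\}$ increase with $i$ and cover the sphere, so one of them is the whole sphere. Put $c=1/i$ for this $i$.

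Recall that $\mu^R$ has law $P$. By Lemma \ref{lem.ergodic} there are $\epsilon_m\to0$ such that, with probability at least $1-\epsilon_m$,
\[
\HH^m(\pi\mu^R)\ge m(\alpha-\epsilon_m)
\quad\text{and}\quad
\min_{|u|=1}\HH^m(\pi_u\pi\mu^R)\ge m(\alpha-1+c).
\]
On this event use \eqref{eq.lower1} or \eqref{eq.lower2}, and elsewhere use $\Phi\ge0$. We get
\[
\Ex\Phi(\nu_R*\tau_v)\ge m\big(\alpha+c\,\pr(|v|\ge b^{-r})-\epsilon_m'\big),
\]
where the sequence $\epsilon'_m\to0$ depends only on $P,\pi,r$. Compare this with \eqref{eq.pieces}. Taking $m$ and then $M$ large enough, we obtain
\[
\pr(|v|\ge b^{-r})\le1/(pr).
\]

\emph{Step 4: conclusion.} The variable $\cell{\theta_1}_r$ takes at most $b^{pr}$ values. When $|v|<b^{-r}$, it is determined by $\theta_2$ up to $3^p$ choices. Since $\F$ is generated by functions of $(\mu,\zeta,G,\pi X)$,
\begin{align*}
\HH(\cell\Delta_{n+r}\mid G,\pi X)&\le\HH(\cell\theta_r\mid\F)=\HH(\cell{\theta_1}_r\mid\F,\theta_2)\\
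&\le\log2+p\log3+pr\,\pr(|v|\ge b^{-r})\le2p+2.\qedhere
\end{align*}
\end{proof}

\subsection{There are countably many rigid subspaces}

\begin{proposition}\label{prop.gap}
Let $W$ be rigid. Suppose that $W_i$ are subspaces of the same dimension as $W$, with $W_i\to W$ and $\limsup h(W_i)\le h(W)$. Then $W_i=W$ for all large $i$.
\end{proposition}
\begin{proof}
Suppose not. Then $0<\dim W<d$, and we may assume $W_i\ne W$ for all $i$. Let $\pi:\R^d\to\R^p$ be a surjection with kernel $W$. Viewing $W_i$ as a graph over $W$, write
\[
W_i=\ker(\pi+b^{-n_i}A_i),
\]
where $A_i$ vanishes on $W^\perp$, $1\le\|A_i\|\le b$, and the integers $n_i$ tend to infinity. Pass to a subsequence with $A_i\to A$. Then $F=W\cap\ker A$ is a proper subspace of $W$, so $h(F)>h(W)$. By Lemma \ref{lem.h}(4),
\begin{equation}\label{eq.infinite}
\HH(\cell{AX}_r\mid\pi X)\to\infty\qquad(r\to\infty).
\end{equation}

Fix $r$ and take $M,l,\kappa$ from Proposition \ref{prop.growth}. Let $L\ge r$, $n=n_i$ and $\Delta=b^{-n}AX_L$. Then
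\[
b^n\big|\pi X+\Delta-(\pi+b^{-n}A_i)X\big|\le\sqrt d\,\big(b^{1-L}+\|A_i-A\|\big).
\]
Also $\HH^{n-M,n+M}((\pi+b^{-n}A_i)X)\le2Mh(W_i)$. Apply Lemma \ref{lem.cont} to $\HH^{-M,M}$. If $L$ and then $i$ are large enough, we find that \eqref{eq.nogrowth} holds and $n\ge L+l$. Hence
\[
\HH\big(\cell{AX_L}_r\,\big|\,\cell{AX_L}_0,\pi X\big)\le2p+2.
\]
Here $\cell{AX_L}_0$ takes $O_{b,d}(1)$ values, and $\cell{AX_L}_r$ determines $\cell{AX}_r$ up to $O_{b,d}(1)$ choices. So $\HH(\cell{AX}_r\mid\pi X)=O_{b,d}(1)$ for every $r$, contradicting \eqref{eq.infinite}.
\end{proof}

\begin{corollary}\label{cor.structure}
There are only countably many rigid subspaces, and for every subspace $V$,
\begin{equation}\label{eq.formula}
h(V)=\min_{W\ \mathrm{rigid}}\{h(W)+\dim W-\dim(V\cap W)\}.
\end{equation}
With $t=h(\{0\})$, we have $h(V)=\min\{t,k\}$ for all $V\in\G$ outside countably many $t$-obstructions.
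\end{corollary}
\begin{proof}
Fix a countable base for each Grassmannian. By Proposition \ref{prop.gap}, every rigid subspace is the unique minimiser of $h$ on some basic open set. This gives countability. Formula \eqref{eq.formula} follows from \eqref{eq.trivial} and Lemma \ref{lem.reduction}.

Lemma \ref{lem.h}(1) gives $h(V)\le\min\{t,k\}$ for $V\in\G$, and $g(W)\ge\max\{t,\dim W\}$ for all $W$. If $h(V)<\min\{t,k\}$ and $W$ attains the minimum in \eqref{eq.formula}, then
\[
\dim(V\cap W)=g(W)-h(V)>\max\{t,\dim W\}-\min\{t,k\}.
\]
So $V$ lies in a $t$-obstruction $\Ob(W,j)$ with $W$ rigid.
\end{proof}

\subsection{Removing ergodicity}

\begin{lemma}\label{lem.baire}
Suppose that the compact set $E\subset\G$ is not covered by countably many $s$-obstructions. Then $E$ carries a probability measure which vanishes on every $s$-obstruction.
\end{lemma}
\begin{proof}
Delete from $E$ every relatively open subset which is covered by countably many obstructions. By the Lindel\"of property, what remains is a non-empty compact set $E'$ in which every obstruction is nowhere dense.

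Each obstruction is defined by a bound on the rank of $\pi_V|_W$. It is therefore the common zero set of some polynomials of degree at most $d$ in the entries of $\pi_V$. Let $N_0$ be the dimension of the space of all such polynomials.

Given non-empty open sets $U_1,\dots,U_N\subset E'$, choose $V_i\in U_i$ successively as follows. For each subset of $\{V_1,\dots,V_{i-1}\}$ which lies in an obstruction, select one such obstruction. Take $V_i$ outside these finitely many nowhere dense sets. If $V_{i_1},\dots,V_{i_q}$ lie in one obstruction, with $i_1<\dots<i_q$, then each of them strictly reduces the space of polynomials vanishing at its predecessors. Hence $q\le N_0$.

The measure $\frac1N\sum\delta_{V_i}$ thus gives every obstruction mass at most $N_0/N$. Consequently, for each $\epsilon>0$, the set
\[
\{\sigma\in\mathcal P(E'):\sup_{\Ob}\sigma(\Ob)<\epsilon\}
\]
is dense. It is also open, since the sets $\{(V,W):\dim(V\cap W)\ge j\}$ are compact. Baire's theorem finishes the proof.
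\end{proof}

\begin{proposition}\label{prop.mixture}
Let $P$ be a CP-distribution, almost all of whose ergodic components $Q$ satisfy $h_Q(\{0\})\le s$. Put $t=h_P(\{0\})$, and suppose that $t=s$ or $s\le k$. Then $h_P(V)=\min\{t,k\}$ for all $V\in\G$ outside countably many $s$-obstructions.
\end{proposition}
\begin{proof}
Otherwise, for some $\epsilon>0$, Lemma \ref{lem.baire} applies to the compact set $\{V:h_P(V)\le\min\{t,k\}-\epsilon\}$. Let $\sigma$ be the resulting measure.

By monotone convergence, $h_P$ is the average of the functions $h_Q$. Write $t_Q=h_Q(\{0\})$. If $t=s$, then $t_Q=s$ almost surely. If $t_Q\le s\le k$, then every $t_Q$-obstruction is an $s$-obstruction. In either case, Corollary \ref{cor.structure} gives $\int h_Q\,d\sigma=\min\{t_Q,k\}$, and the average of these numbers is $\min\{t,k\}$. The function $h_Q(V)$ is jointly lower semicontinuous, so Fubini's theorem gives $\int h_P\,d\sigma=\min\{t,k\}$. This contradicts the choice of $\sigma$.
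\end{proof}

The next lemma produces CP-distributions from sets.

\begin{lemma}[Zooming in]\label{lem.zoom}
Let $\mu_i$ be probability measures carried by sets $K_i\subset[0,1]^d$, and let $N_i\to\infty$. After passing to a subsequence, there is a CP-distribution $P$ with the following properties.
\begin{enumerate}
\item $h_P(\{0\})=\lim\HH^{N_i}(\mu_i)/N_i$.
\item For each $l$, $\HH^{N_i}(\pi_V\mu_i)/N_i\ge e_l(\pi_V)-o(1)$ uniformly in $V$.
\item If the sets $\pi_VK_i$ are all upper $(t,C)$-regular, then $h_Q(V)\le t$ for every CP-distribution $Q$ with $\spt Q\subset\spt P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Define $P_i$ by $\int\psi\,dP_i=N_i^{-1}\sum_{n<N_i}T^n\psi(\mu_i)$. Any weak limit $P$ is a CP-distribution.

For (1), let $\psi$ be the entropy of the first digit. By the chain rule, $N_i\int\psi\,dP_i$ is the entropy of the first $N_i$ digits under $\mu_i$, which is $\HH^{N_i}(\mu_i)+O(1)$. Likewise $\HH(X_n)=n\int\psi\,dP$, so $h_P(\{0\})=\int\psi\,dP$.

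Part (2) follows from \eqref{eq.lea} and the joint continuity of $\psi_{l,\pi}(\mu)$.

In (3), each $\pi_V\mu_i^u$ is carried by the intersection of a ball of radius $\sqrt d$ with a homothetic copy of $\pi_VK_i$. So $\HH^{0,n}(\pi_V\mu_i^u)\le tn+O(1)$, uniformly in $i,u,n$. By continuity this bound holds on $\spt P$.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm.entropy}]
Suppose that there are counterexamples $\mu_i,\sigma_i,\delta_i$ with $\delta_i\to0$. We may assume that $\sigma_i$ converges weakly to some $\sigma$, which then vanishes on every $s$-obstruction. Apply Lemma \ref{lem.zoom} with $N_i=\lfloor\log(1/\delta_i)\rfloor$.

The bound $\mu_i(B(x,r))\le Cr^s$ and part (1) give $h_P(\{0\})\ge s$. By part (3), almost every component has $h_Q(\{0\})\le s$. So Proposition \ref{prop.mixture} gives $\int h_P\,d\sigma=\min\{s,k\}$. Choose $l$ with $\int e_l(\pi_V)\,d\sigma>\min\{s,k\}-\eta$. By part (2) and the continuity of $e_l$,
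\[
\liminf_{i\to\infty}\frac1{N_i}\int\HH^{N_i}(\pi_V\mu_i)\,d\sigma_i(V)>\min\{s,k\}-\eta.
\]
Since $\HH^{N_i}=\HH_{\delta_i}+O(1)$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.sets}]
For (1), the definition of Assouad dimension gives $N_i\to\infty$ and $b^{-N_i}$-separated sets $K_i\subset[0,1]^d$ of size $b^{(s+o(1))N_i}$, each contained in a homothetic copy of $K$. Apply Lemma \ref{lem.zoom} to the uniform measures on the $K_i$. Then $h_P(\{0\})=s$, almost every component has $h_Q(\{0\})\le s$, and $h_P(V)\le\dimA\pi_VK$ for all $V$. Now use Proposition \ref{prop.mixture}.

For the other parts, rescale so that $K\subset[0,1]^d$. Let $K'\subset K$ be non-empty, put $t=\dimB K'$, and suppose that $t=s$ or $s\le k$. Apply Lemma \ref{lem.zoom} to uniform measures on $b^{-N_i}$-separated subsets of $K'$ of size $b^{(t+o(1))N_i}$. Then $h_P(\{0\})=t$, almost every component has $h_Q(\{0\})\le s$, and $\dimB\pi_VK'\ge h_P(V)$ for all $V$. By Proposition \ref{prop.mixture},
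\begin{equation}\label{eq.box}
\dimB\pi_VK'=\min\{t,k\}
\end{equation}
outside countably many $s$-obstructions. Taking $K'=K$ proves (3).

For (2), let $K'$ run over the non-empty intersections of $K$ with open balls of rational centre and radius. Each has positive regular measure, and so has upper box dimension $s$. Thus \eqref{eq.box} holds for all of them, with $t=s$, outside countably many $s$-obstructions. Fix such a $V$. If $\pi_VK$ is covered by countably many closed sets, then Baire's theorem on the compact set $K$ shows that one of them contains some $\pi_VK'$. Hence $\dimP\pi_VK\ge\min\{s,k\}$. The reverse inequality is trivial.
\end{proof}

\section{Proof of Theorem \ref{thm.torus}}\label{section.torus}
The digits of an $\mm$-distributed point form a stationary ergodic process, which we extend to negative times. Let $X$ be the future of this process and let $\mu$ be its conditional law given the past. The law $P$ of $\mu$ is a CP-distribution. It is ergodic, because the associated Markov chain is a factor of the process.

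Write $\overline\HH$ for entropy which is not conditioned on $\mu$. We have $\HH(X_L)=Lh_{\rm KS}(\mm)$ and $\overline\HH(X_L)=Lh_{\rm KS}(\mm)+o(L)$. So the mutual information of $\mu$ and $X_L$ is $o(L)$. Therefore
\begin{equation}\label{eq.past}
\HH(J)\le\overline\HH(J)\le\HH(J)+o(L)
\end{equation}
uniformly over functions $J$ of $X_L$. In particular, for every linear $\pi$,
\begin{equation}\label{eq.entdim}
\HH^n(\pi\mm)=nh(\pi)+o(n).
\end{equation}

\begin{proposition}\label{prop.rational}
Every rigid subspace for this $P$ is rational.
\end{proposition}
\begin{proof}
Let $W\ne\R^d$ be rigid, let $\pi:\R^d\to\R^p$ be a surjection with kernel $W$, and put $\alpha=h(W)$. For large $L$ set
\[
\Delta=-\pi X_L,\qquad N=(d+1)L,\qquad a_n=\HH(\cell\Delta_n\mid\pi X).
\]
We first show that $a_N=o(L)$.

Let $\bar e_i=\HH^{i,i+1}(\pi\mm)$. By concavity $\bar e_i\ge e_i(\pi)$, and $e_i(\pi)\to\alpha$. By \eqref{eq.entdim}, the Ces\`aro means of $\bar e_i$ tend to $\alpha$. So $\bar e_i\to\alpha$ along a set of density one. The unconditional law of $\pi X+\Delta$ is $\pi\mm$ scaled by $b^{-L}$. Thus, for $n\ge L+M$, concavity gives
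\[
\HH^{n-M,n+M}(\pi X+\Delta)\le\sum_{i=n-L-M}^{n-L+M-1}\bar e_i.
\]
Fix $r$ and take the constants of Proposition \ref{prop.growth}. Its hypotheses hold for all but $o(L)$ integers $n\in[L,N)$. For these, $a_{n+r}-a_n\le2p+2$; for the others, $a_{n+r}-a_n\le pr$. Summing,
\[
r(a_N-a_{L+r})\le\sum_{n=L}^{N-1}(a_{n+r}-a_n)\le(2p+2)dL+o(L).
\]
Since $|\pi X+\Delta|=O(b^{-L})$, we have $a_{L+r}=O(r)$. As $r$ is arbitrary, $a_N=o(L)$.

Together with Lemma \ref{lem.h}(3) and \eqref{eq.past}, this gives
\begin{equation}\label{eq.overlap}
\overline\HH(\cell\Delta_N)\le a_N+\II(X_L;\pi X)+o(L)\le L\alpha+o(L).
\end{equation}

Let $W_L$ be the rational subspace spanned by
\[
\{z\in\Z^d:|z|\le\sqrt d\,b^L,\ |\pi z|\le\sqrt p\,b^{-dL}\}.
\]
If two values $u,u'$ of $X_L$ give the same $\cell\Delta_N$, then $b^L(u-u')$ belongs to this set. So $\cell\Delta_N$ determines $\pi_{W_L}X_L$. Splitting $X_{qL}$ into $q$ blocks of length $L$ and using stationarity,
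\[
\overline\HH(\pi_{W_L}X_{qL})\le q\,\overline\HH(\pi_{W_L}X_L)\le q\,\overline\HH(\cell\Delta_N).
\]
Divide by $qL$ and let $q\to\infty$. By \eqref{eq.overlap},
\begin{equation}\label{eq.approx}
\limsup_{L\to\infty}h(W_L)\le h(W).
\end{equation}

Choose a basis of $W_L$ from the spanning set above. Its exterior product is a non-zero integer vector, so it has norm at least $1$. By Cramer's rule, a unit vector $y\in W_L$ has coefficients $O(b^{(d-1)L})$ in this basis. Hence $|\pi y|=O(b^{-L})$. Along a subsequence, therefore, $W_L$ has constant dimension and converges to a subspace $F\subset W$. Lower semicontinuity and \eqref{eq.approx} give $h(F)\le h(W)$, so $F=W$ by rigidity. Proposition \ref{prop.gap} now shows that $W=W_L$ for some $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.torus}]
By \eqref{eq.trivial}, \eqref{eq.formula} and Proposition \ref{prop.rational}, the minimum in \eqref{eq.formula} may be taken over all rational $W$. For such a $W$, choose an integer matrix $\pi$ with kernel $W$ and $\pi\Z^d=\Z^p$. Then $\pi X$ modulo $\Z^p$ has law $\mm_W$. Reduction modulo $\Z^p$ is boundedly many-to-one on $\pi[0,1]^d$. So \eqref{eq.entdim} gives $h(W)=h_{\rm KS}(\mm_W)/\log b$.

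It remains to identify $h(V)$ with $\dimH\pi_V\mm$. We use the theorem of Hochman and Shmerkin \cite[Theorem 8.2]{HS} that, for an ergodic CP-distribution and a fixed $V$,
\[
\dimH\pi_V\mu\ge\lim_{n\to\infty}\frac1n\int\HH^n(\pi_V\nu)\,dP(\nu)=h(V)
\]
for $P$-almost every $\mu$. Since $\mm=\int\mu\,dP(\mu)$, it follows that $\dimH\pi_V\mm\ge h(V)$. The opposite inequality follows from \eqref{eq.entdim}, as Hausdorff dimension is at most entropy dimension \cite{FLR}. This proves the formula.

Suppose now that $\dim(V\cap W)=\max\{0,\dim W-k\}$ for all rational $W$. The term indexed by $W$ is at least $h(\{0\})$ if $\dim W\le k$, and at least $k$ otherwise. Hence $\dimH\pi_V\mm=\min\{k,h_{\rm KS}(\mm)/\log b\}$. A closed invariant set $K$ has topological entropy $\dimH K\cdot\log b$ \cite{Fu67}, so the last assertion follows from the variational principle.
\end{proof}

\section{Sharpness of Theorem \ref{thm.sets}}\label{section.sharp}
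Fix $0<s<d$ and an $s$-obstruction $\Ob(W,j)$. Let $K_0\subset\R$ be a compact Ahlfors-regular set of dimension $s-\lfloor s\rfloor$, or a point if $s$ is an integer. Let $K$ be an isometric copy of $[0,1]^{\lfloor s\rfloor}\times K_0$. This is an $(s,C)$-regular set. Take any $V\in\Ob(W,j)$.

If $s\le\dim W$, place $K$ inside $W$. Then $\pi_VK$ lies in a subspace of dimension at most $\dim W-j<\min\{s,k\}$.

If $s>\dim W$, place $K$ so that the span $W'$ of the cube contains $W$. Then $\pi_VK$ lies in the sum of the subspace $\pi_VW'$ and an affine image of $K_0$. Thus
\[
\dimA\pi_VK\le(\lfloor s\rfloor-j)+(s-\lfloor s\rfloor)=s-j<\min\{s,k\}.
\]

In both cases all of $\Ob(W,j)$ is exceptional, for Assouad dimension and for packing dimension. Now take
\[
(\dim W,j)=
\begin{cases}
(\lceil s\rceil,1)&\text{if }s\le k,\\
(\lfloor s\rfloor,\lfloor s\rfloor-k+1)&\text{if }s>k.
\end{cases}
\]
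This gives a non-empty $s$-obstruction of codimension $\lfloor|s-k|\rfloor+1$, so \eqref{eq.bound} is attained.

Finally, two limitations are already visible in the plane. Finitely many obstructions do not suffice, since a regular set can have a dense set of exceptional directions \cite{Wu}. Nor can packing dimension be replaced by Hausdorff dimension in Theorem \ref{thm.sets}(2): there is an Ahlfors $1$-regular set whose projections have Hausdorff dimension zero in a residual set of directions \cite[Theorem 1.5]{Or15}.

\begin{thebibliography}{BKK26}

\bibitem[AS24]{AS} A. Algom and P. Shmerkin, \emph{On the dimension of orthogonal projections of self-similar measures}, arXiv preprint, 2024.

\bibitem[BKK26]{BKK} B. B\'ar\'any, A. K\"aenm\"aki and I. Kolossv\'ary, \emph{Projections of self-affine sets onto lines}, arXiv:2607.14740.

\bibitem[Fal82]{Fal} K. J. Falconer, \emph{Hausdorff dimension and the exceptional set of projections}, Mathematika 29 (1982).

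\bibitem[FFS21]{FFS} K. J. Falconer, J. M. Fraser and P. Shmerkin, \emph{Assouad dimension influences the box and packing dimensions of orthogonal projections}, J. Fractal Geom. 8 (2021).

\bibitem[FLR02]{FLR} A.-H. Fan, K.-S. Lau and H. Rao, \emph{Relationships between different dimensions of a measure}, Monatsh. Math. 135 (2002).

\bibitem[Fra18]{Fr} J. M. Fraser, \emph{Distance sets, orthogonal projections and passing to weak tangents}, Israel J. Math. 226 (2018).

\bibitem[Fur67]{Fu67} H. Furstenberg, \emph{Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation}, Math. Systems Theory 1 (1967).

\bibitem[Fur08]{Fu08} H. Furstenberg, \emph{Ergodic fractal measures and dimension conservation}, Ergodic Theory Dynam. Systems 28 (2008).

\bibitem[He20]{He} W. He, \emph{Orthogonal projections of discretized sets}, J. Fractal Geom. 7 (2020).

\bibitem[Hoc14]{Ho14} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. 180 (2014).

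\bibitem[Hoc15]{Ho15} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy in $\R^d$}, arXiv:1503.09043.

\bibitem[HS12]{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012).

\bibitem[JR21]{JR} T. Jordan and A. Rapaport, \emph{Dimension of ergodic measures projected onto self-similar sets with overlaps}, Proc. Lond. Math. Soc. 122 (2021).

\bibitem[LPZ26]{LPZ} J. Li, W. Pan and Z. Zhang, \emph{Dimension of affine iterated function systems on $\R^d$}, arXiv:2610.15485.

\bibitem[Mar54]{Mar} J. M. Marstrand, \emph{Some fundamental geometrical properties of plane sets of fractional dimensions}, Proc. Lond. Math. Soc. 4 (1954).

\bibitem[Mat75]{Mat} P. Mattila, \emph{Hausdorff dimension, orthogonal projections and intersections with planes}, Ann. Acad. Sci. Fenn. Ser. A I Math. 1 (1975).

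\bibitem[MO25]{MO} A. M\'ath\'e and W. O'Regan, \emph{Discretised sum-product theorems by Shannon-type inequalities}, J. Lond. Math. Soc. 112 (2025).

\bibitem[Ope26]{OAI} OpenAI, \emph{The entropy-rate dimension formula for self-similar measures on the line}, preprint, September 2026, github.com/openai/math.

\bibitem[O'R25]{OR} W. O'Regan, \emph{Sum-product phenomena for Ahlfors-regular sets}, arXiv preprint, January 2025.

\bibitem[Orp15]{Or15} T. Orponen, \emph{On the packing dimension and category of exceptional sets of orthogonal projections}, Ann. Mat. Pura Appl. 194 (2015).

\bibitem[Orp21]{Or21} T. Orponen, \emph{On the Assouad dimension of projections}, Proc. Lond. Math. Soc. 122 (2021).

\bibitem[Orp24]{Or24} T. Orponen, \emph{On the projections of Ahlfors regular sets in the plane}, arXiv:2410.06872.

\bibitem[OS26]{OS} T. Orponen and P. Shmerkin, \emph{Spread-out Furstenberg sets I: the sticky case}, arXiv:2610.13677.

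\bibitem[Rap22]{Ra} A. Rapaport, \emph{Proof of the exact overlaps conjecture for systems with algebraic contractions}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem[Var19]{Va} P. P. Varj\'u, \emph{Absolute continuity of Bernoulli convolutions for algebraic parameters}, J. Amer. Math. Soc. 32 (2019).

\bibitem[Wu25]{Wu} M. Wu, \emph{Projection theorems with countably many exceptions and applications to the exact overlaps conjecture}, arXiv:2503.21923.

\end{thebibliography}
\end{document}
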